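# Continuously parametrized Besicovitch sets of measure zero exist exactly in dimensions n ≥ 4

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be the projective space of lines $e$ through the origin of $\mathbb R^n$, where $n\ge2$, and put $m=n-1$. A *field* is a continuous map $p:M\to\mathbb R^n$. The compact set

$$K(p,L)=\{p(e)+u:\ e\in M,\ u\in e,\ |u|\le L\}$$

contains a segment of length $2L$ in every direction, and the segment depends continuously on its direction. Can such a set have measure zero?

The local version of the question concerns *Kakeya maps*. For a continuous map $c$ from the closed unit ball of $\mathbb R^m$ to $\mathbb R^m$, can the set

$$K_c=\{(t,c(v)+tv):\ |v|\le1,\ 0\le t\le1\}$$

have measure zero?

**Previous results.**

- For $n=2$ the answer is no, by an argument of Tao (see [ON]).
- Järvenpää, Järvenpää, Keleti and Máthé [JJKM] showed that in every dimension, unit segments parametrized continuously by direction can fill a set of *arbitrarily small* measure. For $n\ge3$ they obtained measure zero when the segments are parametrized by time instead of direction.
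- Fu and Gan [FG] used degree theory to prove $|K_c|>0$ when $c$ is Hölder continuous of exponent greater than $n(n-2)/(n-1)^2$, or is continuous and satisfies a Sobolev condition.

To my knowledge, the question for merely continuous maps was open in every dimension $n\ge3$. We settle it in all of them.

**Theorem A.** For every $n\ge4$ there is a field $p$ with $|K(p,1)|=0$. There is also a continuous $c$ with $|K_c|=0$.

**Theorem B.** For $n=3$, every set $K_c$, and every set $K(p,L)$ with $L>0$, has nonempty interior.

The segments of $K(p,L)$ with directions near one fixed direction all cross a common slab. Hence $K(p,L)$ contains an affine copy of some $K_c$. It therefore suffices to prove Theorem A for fields and Theorem B for Kakeya maps.

The main step towards Theorem A shows that the topological degree is the only obstruction to compression. Fix $R\ge1$ and $I=[-R,R]$. The *sweep* of $\Lambda\subset\mathbb R^m\times\mathbb R^m$ is

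$$\Sigma(\Lambda)=\{(t,x+tv):\ t\in I,\ (x,v)\in\Lambda\}.$$

Write $\Sigma(c)$ for the sweep of the graph $\{(c(v),v)\}$. All cubes and boxes are axis-parallel. For a closed cube $D\subset\mathbb R^m$ and a continuous $c:D\to\mathbb R^m$, put

$$Z(c)=\Sigma(c|_{\partial D})\cup\{(t,y):\ t\in I,\ \deg(c+t\,\mathrm{id},D,y)\ne0\}.$$

Every continuous $c'$ with the same boundary values as $c$ satisfies $\Sigma(c')\supset Z(c)$.

**Theorem C.** Let $m\ge3$ and $\eta>0$. There is a continuous $c':D\to\mathbb R^m$ with $c'=c$ on $\partial D$ and $|\Sigma(c')\setminus Z(c)|<\eta$. If $|c-x^0|_\infty<r$ for some point $x^0$, and $D$ has side at most $r/R$, we can also arrange $|c'-x^0|_\infty<2r$.

**Method.** Besicovitch's construction uses Pál joins, which slide the needle far away. They cannot be used in a uniformly convergent iteration. Héra and Laczkovich [HL] had to do without Pál joins for circular arcs. Their idea was to use Cunningham's sprouting [Cu] so that the remaining joins are copies of the original problem, of total size at most $q<1$ times the original, and then to iterate.

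We use this idea in Lemma 2 to split a translation into pieces, each of which is expensive only in one short time window. Products of pieces from different windows cost almost nothing. This gives Theorem C and a global compression step (§5). A Whitney-type cancellation (§6) then allows the compression to be repeated with summable displacements.

We constantly use the following fact: the measure swept by a small neighbourhood of a compact family of segments is arbitrarily close to the measure swept by the family.

## 2. Proof of Theorem B

Let $D$ be the closed unit disc, and put $f_t=c+t\,\mathrm{id}:D\to\mathbb R^2$.

**Claim.** The set $f_t(D)$ has empty interior for at most two values of $t$.

The claim implies the theorem. For each rational closed disc $B$, the set $\{t:B\subset f_t(D)\}$ is closed. These sets cover all but two points of $[0,1]$, so by Baire's theorem one of them contains a subinterval.

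We use the following classical facts [Ku, Na].

- A map of compact metric spaces factors as a monotone surjection followed by a light map. Light maps do not lower dimension.
- A monotone image of a disc is a unicoherent Peano continuum. If its dimension is at most one, it is a dendrite, possibly a point.
- A dendrite $T$ contains finite trees $T'$ whose first-point retractions $T\to T'$ are arbitrarily close to the identity. Such a retraction is constant on each of the countably many components of $T\setminus T'$.

Products of dendrites were used in a similar way in [DLR]. For sums of continua, compare [BJJ].

*Proof of the claim.* Suppose that $f_a(D)$ and $f_b(D)$ have empty interior, with $a\ne b$. These sets have topological dimension at most one. Thus $f_a=\alpha\circ g_1$ and $f_b=\beta\circ g_2$, where $g_i$ maps $D$ onto a dendrite $T_i$. Since $f_b-f_a=(b-a)\,\mathrm{id}$, the map $g=(g_1,g_2)$ is an embedding.

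Take retractions $r_i:T_i\to T_i'$ very close to the identity, and subdivide the trees $T_i'$ finely. Suppose that $(r_1g_1,r_2g_2)$ omits a point of every open 2-cell of $T_1'\times T_2'$. Radial projection then gives a map of $D$ into a graph which is uniformly close to $g$, and so has uniformly small fibres. For sufficiently fine choices this contradicts $\dim D=2$. Hence some 2-cell $A\times B$ is covered.

We have $r_i^{-1}(x)=\{x\}$ for all but countably many $x\in T_i'$. So $g(D)$ contains a dense subset of $A\times B$, and hence all of it. For $v=g^{-1}(x,y)$ with $(x,y)\in A\times B$,

$$(b-a)v=\beta(y)-\alpha(x),\qquad (b-a)f_t(v)=(b-t)\alpha(x)+(t-a)\beta(y).$$

The first expression is injective on a square, so its image lies in no line. Consequently some chord of $\alpha(A)$ and some chord of $\beta(B)$ are linearly independent.

For $t\ne a,b$, it follows that $f_t(D)$ contains the sum of two paths $\gamma_1,\gamma_2:[0,1]\to\mathbb R^2$ with independent increments $w_i=\gamma_i(1)-\gamma_i(0)$. Extend them to $\mathbb R$ by $\gamma_i(s+1)=\gamma_i(s)+w_i$. The map $(s,s')\mapsto\gamma_1(s)+\gamma_2(s')$ is a bounded perturbation of a linear isomorphism, so it is onto. Thus countably many translates of $f_t(D)$ cover the plane, and $f_t(D)$ has an interior point. ∎

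## 3. Planar constructions

A point $(x,v)\in\mathbb R^2$ represents the line $t\mapsto\pi_t(x,v)=x+tv$. A segment in this plane is *vertical* if $v$ is constant on it. It has *pivot* $s$ if $\pi_s$ is constant on it. Its *width* is the length of its $v$-projection. A segment with pivot $s$ and width $w$ has $\pi_t$-image of length $|t-s|w$.

To *replace* a segment means to substitute a polygonal path with the same endpoints, lying in an arbitrarily small prescribed neighbourhood of the segment.

If a finite union of segments $P$ satisfies $|\pi_tP|<\eta$ on a compact set of times, then so does a small neighbourhood of $P$. Such estimates therefore survive later replacements.

**Lemma 1 (sprouting).** Let $s'\in\mathbb R$ and $\eta>0$. A segment with pivot $s$ and width $w$ can be replaced by a path consisting of:

- vertical segments of total length $w|s-s'|$;
- segments with pivot $s'$ whose union $P$ satisfies $|\pi_tP|<\eta$ for all $t$ between $s$ and $s'$.

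*Proof.* Put $s_k=s+k(s'-s)/N$. At step $k=1,\dots,N$, replace every segment with pivot $s_{k-1}$ by a fine staircase of vertical segments and segments with pivot $s_k$. The total width stays $w$, and the added vertical length is $w|s-s'|/N$.

The union $P_k$ of the segments with pivot $s_k$ satisfies $|\pi_tP_k|\le w|t-s_k|$. Make the later staircases so fine that $|\pi_tP_N|\le w|t-s_k|+\eta/2$ for all $k$ and all $t$ between $s$ and $s'$. This suffices if $N$ is large. ∎

Starting with a staircase of pivot $-R$ and sprouting to $R$ gives the following.

**(V)** Any segment can be replaced by a path whose nonvertical part $P$ satisfies $|\pi_tP|<\eta$ for all $t\in I$.

The next lemma is close to a theorem of Chang and Csörnyei [CC]. The Héra–Laczkovich recursion gives a short proof.

**Lemma 2 (colouring).** Let $J_1<\dots<J_N$ be disjoint closed intervals in $I$, and let $\eta>0$. Any vertical segment $a$ can be replaced by a path with nonvertical part $P$, whose vertical segments are divided into colour classes $a^1,\dots,a^N$, such that

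$$|\pi_tP|<\eta\quad(t\in I),\qquad |\pi_ta^j|<\eta\quad(t\in J_k,\ k\ne j).$$

*Proof.* Put $\alpha=\max J_1$ and $\beta=\min J_2$, and let $\ell$ be the length of $a$. Replace $a$ by a fine zigzag of segments with pivots $-R$ and $R$. Each of these two families has total width $\ell/2R$.

Sprout the first family from $-R$ to $\alpha$, and the second from $R$ to $\beta$. The resulting nonvertical families have arbitrarily small projections on $[-R,\alpha]$ and on $[\beta,R]$, respectively. The remaining vertical joins have total length

$$\frac{\ell}{2R}\big((\alpha+R)+(R-\beta)\big)=q\ell,\qquad q=1-\frac{\beta-\alpha}{2R}<1.$$

Repeat the construction on these joins. After $k$ rounds the joins have total length $q^k\ell$. When this is small enough, assign them to either family. Now apply (V) to every nonvertical segment. The vertical segments then form two classes, one with small projections on $[\beta,R]$ and one with small projections on $[-R,\alpha]$.

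Give the first class colour 1. Treat the segments of the second class in the same way, using the gap between $J_2$ and $J_3$. Stay close enough to preserve their estimate on $J_1$. Continue through all the gaps, and give the last remaining class colour $N$. There are finitely many operations, and each error can be made arbitrarily small. ∎

We also need a standard Venetian blind lemma, going back to Davies [Da].

**Lemma 3.** Let $J\subset I$ be a closed interval and let $\tau,\eta>0$. Every neighbourhood of a vertical segment $a$ contains a finite union of segments $P$ such that

- $\pi_tP\supset\pi_ta$ for $t\in J$;
- $|\pi_tP|<\eta$ for $t\in I'=\{t\in I:\operatorname{dist}(t,J)\ge\tau\}$.

*Proof.* We may assume $I'\ne\emptyset$. Take a fine net $s_1<\dots<s_N$ in $I'$. Cut $a$ into short pieces. For a piece of length $l$, substitute the segment with the same midpoint, pivot $s_1$ and width $l/\tau$.

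To pass from $s_k$ to $s_{k+1}$, again cut into short pieces and keep their midpoints. Change the pivot, and multiply each width by $1+(s_{k+1}-s_k)/\tau$.

For $t\in J$ the projections only increase. The total width stays below $w=\operatorname{length}(a)\,\tau^{-1}e^{2R/\tau}$. As in Lemma 1, sufficiently fine cutting gives $|\pi_tP|\le w\min_k|t-s_k|+\eta/2$ on $I'$. ∎

## 4. Proof of Theorem C

From now on $m\ge3$.

### 4.1. Pushing into grids

The following is a Federer–Fleming projection onto grids positioned by (V).

**Lemma 4.** Let $X,D\subset\mathbb R^m$ be closed cubes, and let $\eta>0$. There is a compact $N\subset\mathbb R^m\times D$ with $|\Sigma(N)|<\eta$ and the following property.

Let $\Delta$ be a compact polyhedron of dimension at most $m$, and let $(h,\gamma):\Delta\to X\times D$ be continuous. Then there are a triangulation of $\Delta$ and a continuous map $h'$, defined off the barycentres of the $m$-simplices, such that $|h'-h|<\eta$ and $(h',\gamma)$ takes values in $N$. On each $m$-simplex, $h'$ is constant along rays from the barycentre and takes values in finitely many hyperplanes of the form $x_i=\text{const}$.

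*Proof.* Take $\delta\ll\eta$, and $T$ with $D\subset[-T,T]^m$. Apply (V) to $\{0\}\times[-T,T]$. The resulting set $P$ has $v$-projection containing $[-T,T]$. It has a compact neighbourhood $P^+$ with $|\pi_tP^+|<\eta'$ on $I$, where $\eta'$ is at our disposal. Let $X^+$ be a slightly larger cube than $X$, and put

$$N=\{(x,v)\in X^+\times D:\ (x_i,v_i)\in P^++(\delta\mathbb Z\times\{0\})\text{ for some }i\}.$$

Then $|\Sigma(N)|=O(\eta'/\delta)$, which is less than $\eta$ for small $\eta'$.

Every point of $D$ has a neighbourhood $O$ and a grid $S=\bigcup_i\{x:x_i\in b_i+\delta\mathbb Z\}$ with $(S\cap X^+)\times O\subset N$. Triangulate $\Delta$ so finely that $h$ oscillates by less than $\delta$ on each simplex, and $\gamma$ maps the closed star of each vertex $a$ into one such $O$. Call the corresponding grid $S_a$. For a simplex $\sigma$, let $S_\sigma$ be the union of the grids of its vertices. The complement of $S_\sigma$ consists of open boxes with sides at most $\delta$.

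Define $h'$ by induction on skeleta, with $h'(\sigma)\subset S_\sigma$. If $\dim\sigma<m$, extend from $\partial\sigma$ while staying within $O(\delta)$ of $h$. Perturb the extension to miss the centres of the boxes, and project radially onto $S_\sigma$. If $\dim\sigma=m$, extend constantly along rays. ∎

### 4.2. Charges

Fix cubes $X=\prod X_i$ and $D=\prod D_i$. Let $V_i$ be the group of finite integer combinations of oriented vertical segments in the interior of $X_i\times D_i$, modulo subdivision.

A *charge* is an element $\mathcal T$ of $V_1\otimes\dots\otimes V_m$. Equivalently, it is a family of integer-valued step functions $u_v$ on $X$, zero for all but finitely many $v$. Its *support* and *density* are

$$\operatorname{supp}\mathcal T=\bigcup_v\operatorname{supp}u_v\times\{v\},\qquad U(t,y)=\sum_vu_v(y-tv).$$

Let $P\subset\mathbb R^2$ be compact. Consider trapezoids in the interior of $X_i\times D_i$ with two vertical sides, possibly degenerate, and the other two sides in $P$. Let $\sim_P$ be the additive equivalence on $V_i$ generated by identifying the two vertical sides, both oriented by increasing $x$. Extend it to charges by allowing such a substitution in any factor.

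*If a closed polygonal path in this rectangle has nonvertical part in $P$, then the sum of its vertical segments is $\sim_P0$.* To see this, cut along the vertical lines through all vertices and crossings. Each strip is crossed equally often in the two directions. Pair opposite crossings and subtract the boundaries of the resulting trapezoids. What remains is a cycle supported on finitely many vertical lines, and is therefore zero.

In particular, Lemma 2 gives $a\sim_P\sum_ja^j$.

Put $\widehat P=\{(x,v)\in X\times D:(x_i,v_i)\in P\text{ for some }i\}$. Then $|\Sigma(\widehat P)|=O(\sup_{t\in I}|\pi_tP|)$.

A *punctured map* is a continuous $c:D\setminus F\to\operatorname{int}X$, where $F\subset\operatorname{int}D$ is finite, with the following behaviour near each $v\in F$. It is constant along rays from $v$, and it takes values in finitely many hyperplanes $x_i=\text{const}$. Its charge is given by letting $u_v(x)$ be the winding number about $x$ of the restriction of $c$ to a small sphere around $v$. Let $\Gamma(c)$ be the closure of its graph.

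We transport charges by a dipole construction of the kind used in [BCL].

**Lemma 5.** Let $c$ be a punctured map with charge $\mathcal T\sim_P\mathcal T'$, and let $\eta>0$. There is a continuous $c':D\to\operatorname{int}X$, equal to $c$ on $\partial D$, with

$$|\Sigma(c')|<|\Sigma(\Gamma(c)\cup\widehat P\cup\operatorname{supp}\mathcal T')|+\eta.$$

*Proof.* The difference $\mathcal T'-\mathcal T$ is a finite sum of terms

$$B(1)\times\{v(1)\}-B(0)\times\{v(0)\}.$$

In each term, $B(s)$ is a box and only one coordinate of $B(s)$ and $v(s)$ varies, running through a trapezoid. Let $G$ be the union of the sets $\partial B(s)\times\{v(s)\}$ over all terms and all $s\in[0,1]$. The faces normal to the varying coordinate lie in $\widehat P$. Every other face sweeps a subset of a fixed hyperplane. Thus $\Sigma(G)\setminus\Sigma(\widehat P)$ is null.

Enlarge $F$ to contain all the points $v(0)$ and $v(1)$. For each $v\in F$, subdivide $X$ into boxes so that the union $S_v$ of their boundaries contains the fibre of $\Gamma(c)$ over $v$ and all the sets $\partial B(0),\partial B(1)$. Let $W$ be a small open neighbourhood of

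$$\Gamma(c)\cup G\cup\operatorname{supp}\mathcal T'\cup\bigcup_{v\in F}S_v\times\{v\}.$$

Its sweep satisfies the required bound.

Write $\mathcal T'=(u'_v)$. Obtain $X_v$ from $\operatorname{int}X$ by removing a slightly shrunken closed copy of each box on which $u'_v=0$. Choose small disjoint closed balls $D_v$ around the points of $F$. We can arrange $X_v\times D_v\subset W$ and $c(D_v\setminus\{v\})\subset X_v$.

The set $X_v$ is homotopy equivalent to a wedge of $(m-1)$-spheres, and $m-1\ge2$. By the Hurewicz theorem, a map $\partial D_v\to X_v$ extends over $D_v$ if its winding numbers about all removed boxes vanish.

For each term, approximate $v(s)$ by a smooth embedded arc $\gamma$ in $\operatorname{int}D$ from $\partial D_{v(0)}$ to $\partial D_{v(1)}$. It should meet the balls only at its ends, and transversally. As $m\ge3$, the arcs can be chosen disjoint. If the balls are small, we can keep $\partial B(s)\times\{\gamma(s)\}\subset W$.

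Let $A_s$ be the coordinatewise nondecreasing affine map of $[0,1]^m$ onto $B(s)$. Choose $H:[0,1]^2\to\operatorname{int}X$ with

$$H(s,0)=c(\gamma(s)),\qquad H(s,1)=A_s(0),$$

such that $H(0,\cdot)$ and $H(1,\cdot)$ lie in $X_{v(0)}$ and $X_{v(1)}$, respectively. The map $(s,\lambda)\mapsto(H(s,\lambda),\gamma(s))$ sends a collar of the boundary into $W$. We may take it smooth on a closed square covering the rest. That part sweeps a null set, because $3<n$. Add a small neighbourhood of its image to $W$, preserving the bound.

Take disjoint thin tubes around the arcs, with coordinates $(s,z)\in[0,1]\times\mathbb B^{m-1}$ and end discs on the spheres $\partial D_v$. Let $\omega:\mathbb B^{m-1}\to\partial[0,1]^m$ send the boundary to $0$ and have degree $\pm1$. In the tube, replace $c$ by

$$c'(s,z)=\begin{cases}A_s(\omega(2z)),&|z|\le\frac12,\\ H(s,2-2|z|)+(2|z|-1)\big(c(s,z)-c(s,0)\big),&|z|\ge\frac12.\end{cases}$$

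For thin tubes the new graph lies in $W$, and each $\partial D_v$ still maps into $X_v$.

The two end discs of a tube have opposite orientations. With the appropriate sign of $\omega$, the winding function therefore changes by $-1_{B(0)}$ at $v(0)$ and by $+1_{B(1)}$ at $v(1)$. After all these changes, the winding number of $c'|_{\partial D_v}$ about each removed box is the value of $u'_v$ there, which is zero. Extend $c'$ over each $D_v$ with values in $X_v$. ∎

### 4.3. Cancelling a charge

We now prove Theorem C. Its last hypothesis always holds for some $r$. Let $X$ be the cube with centre $x^0$ and half-side $2r$.

Apply Lemma 4 to $(c,\mathrm{id})$ with a very small parameter, and interpolate back to $c$ in a thin collar of $\partial D$. This gives a punctured map $c_0$ with the same boundary values as $c$, such that $|c_0-x^0|_\infty<r$ and

$$|\Sigma(\Gamma(c_0))\setminus Z(c)|<\eta.$$

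Let $\mathcal T$ be its charge and $U$ the density. By additivity of degree, $U(t,y)=\deg(c+t\,\mathrm{id},D,y)$ almost everywhere off $\Sigma(\Gamma(c_0))$, for $t\in I$. Hence $|\{U\ne0\}\setminus Z(c)|<\eta$ in this time range.

By Lemma 5, and since $\eta$ is arbitrary, it remains to find $\mathcal T'\sim_P\mathcal T$ with

$$|\Sigma(\widehat P)|<\eta,\qquad|\Sigma(\operatorname{supp}\mathcal T')\setminus\{U\ne0\}|<\eta.\tag{1}$$

Write $\mathcal T$ as a finite sum of products $a_1\otimes\dots\otimes a_m$ of oriented segments. Implied constants below may depend on this sum and on $X,D,R$, but not on $\tau$.

Divide $I$ into $N$ intervals of length $\tau$. Shrink them to disjoint closed intervals $J_j$ covering all but measure $\tau$ of $I$, and pick $t_j\in J_j$. Let $v^0$ be the centre of $D$.

For a factor $a\in V_i$, let $h_ja$ be the vertical segment at $v=v_i^0$ with the same oriented image under $\pi_{t_j}$. It lies inside the rectangle because $D$ has side at most $r/R$. Corresponding endpoints of $a$ and $h_ja$ are joined by segments with pivot $t_j$. Applying (V) to these gives a vertical chain $r_ja$ with

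$$a\sim h_ja+r_ja,\qquad|\pi_t(r_ja)|=O(\tau)\quad(t\in J_j).$$

For each $i$ and $j$, cut the segments $h_ja$ into common non-overlapping *elementary* segments. Apply Lemma 2 to every factor $a$ and every elementary segment, staying within distance $\tau$. Define $(h_ja)^l$ by linearity.

Let $P$ collect all the nonvertical segments produced, and write $\sim$ for $\sim_P$. Choose the errors so small that:

- $|\pi_tP|<\tau^2$ on $I$;
- for each $l$, the union of all segments of colour $l$ has projection less than $\tau^2$ on every $J_k$ with $k\ne l$.

Comparing the colourings of $a$ and $h_ja$ gives

$$a^j\sim(h_ja)^j+\rho_ja,\qquad \rho_ja:=r_ja+\sum_{l\ne j}\big((h_ja)^l-a^l\big).$$

Expand $\mathcal T$ using $a\sim\sum_ja^j$. In each single-colour product $a_1^j\otimes\dots\otimes a_m^j$, apply the last relation to one factor at a time. We obtain $\mathcal T\sim\mathcal T'$, where $\mathcal T'$ is a sum of terms of three kinds:

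1. products of coloured factors in which two different colours occur;
2. products with one factor $\rho_ja$ and all other factors of colour $j$;
3. the charges $\mathcal T_j=\sum(h_ja_1)^j\otimes\dots\otimes(h_ja_m)^j$, summed over the terms of $\mathcal T$.

By multilinearity,

$$\mathcal T_j=\sum_bU_j(b)\,b_1^j\otimes\dots\otimes b_m^j.$$

Here $b=\prod b_i$ runs over the elementary boxes, and $U_j(b)$ is the value of $U(t_j,\cdot)$ on the interior of $b+t_jv^0$.

Fix $t\in J_k$ and consider the slice of the sweep at time $t$. All products with a factor of a colour other than $k$ together contribute measure $O(N\tau^2)=O(\tau)$. This accounts for kind 1, and for kinds 2 and 3 with $j\ne k$. Products containing some $\rho_ka$ also contribute $O(\tau)$.

The slice from $\mathcal T_k$ lies in an $O(\tau)$-neighbourhood of $\{U(t_k,\cdot)\ne0\}$. The function $U$ is built from a fixed number of boxes moving at bounded speed. So this neighbourhood exceeds $\{U(t,\cdot)\ne0\}$ by measure $O(\tau)$.

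Times outside $\bigcup J_k$ contribute volume $O(\tau)$. For small $\tau$ we obtain (1), and Theorem C follows. ∎

## 5. Global compression

From now on $R=10$ and $Q_0=[-10,10]^n$. Constants $C$ depend only on $n$. In Propositions 6 and 9 the given field has norm at most 6, and $1\le L\le2$. The numbers $\varepsilon$ and $\rho$ are smaller than a dimensional constant, so all the segments that occur lie in $Q_0$.

In *chart* $i$, the $i$-th coordinate of $\mathbb R^n$ is the time $t$, and a direction is spanned by $(1,v)$. A field $p(e)=(t(e),y(e))$ determines the map $c(v)=y(e)-t(e)v$. To change $c$ by a vector $w$ means to add $(0,w)$ to $p$. The $n$ cubes $|v|_\infty\le1$ tile $M$. Subdividing them equally gives arbitrarily fine cubical decompositions of $M$.

Call $(p,L)$ *$\varepsilon$-porous* if every point of $\mathbb R^n$ is at distance less than $\varepsilon$ from the complement of $K(p,L)$. By compactness, this survives sufficiently small uniform perturbations of $p$.

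**Proposition 6.** If $(p,L)$ is $\varepsilon$-porous and $\eta>0$, there is a smooth field $q$ with

$$\|q-p\|\le C\varepsilon,\qquad|K(q,L-C\varepsilon)|<\eta.$$

*Proof.* We may assume that $p$ is smooth, and it suffices to find a continuous $q$. By porosity and compactness, $Q_0$ has a finite partition into Borel sets $Q$, with vectors $|w_Q|<\varepsilon$, such that

$$Q\cap K(p+w_Q,L)=\emptyset.\tag{2}$$

Take a cubical decomposition of $M$ in which the diameters of the cells, and the oscillation of $p$ on them, are much smaller than $\varepsilon$.

*Degrees and fluxes.* Orient each cell $\sigma$ and each $(m-1)$-face $\phi$. Over each of them choose a continuous unit vector $\nu(e)\in e$. For a field $p'$, let $d_\sigma[p'](z)$ be the degree at $z$ of the proper map

$$\sigma\times\mathbb R\to\mathbb R^n,\qquad(e,s)\mapsto p'(e)+s\nu(e).$$

Up to sign, this is the degree in Theorem C.

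For a Lipschitz homotopy $h:\phi\times[0,1]\to\mathbb R^n$, let its *flux* $\Phi_\phi[h](z)$ be the degree at $z$ of $(e,\lambda,s)\mapsto h(e,\lambda)+s\nu(e)$. If $h$ is a homotopy from $p$ to $p'$ which is Lipschitz over the faces, then almost everywhere

$$d_\sigma[p']-d_\sigma[p]=\sum_{\phi\subset\partial\sigma}\iota_{\sigma\phi}\,\Phi_\phi[h].\tag{3}$$

The signs $\iota_{\sigma\phi}$ do not depend on $h$. Indeed, (3) says that a proper map on $\sigma\times[0,1]\times\mathbb R$ has degree zero on the boundary.

Define $g_\phi$ on $Q_0$ by letting it equal, on each $Q$, the flux of the translation $p+\lambda w_Q$.

*Claim.* We can change $p$ inside $\phi$, by a Lipschitz perturbation of size at most $C\varepsilon$, so that the linear homotopy has flux $g_\phi$ on $Q_0$ outside a set of arbitrarily small measure.

Work in the chart of an adjacent cell. Let $(x^0,v^0)$ be the line of $p$ at the centre of $\phi$. The integer-valued function $g_\phi$ vanishes unless $|y-x^0-tv^0|\le C\varepsilon$. Outside a set of arbitrarily small measure, it therefore equals a finite sum of functions

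$$\pm1_J(t)\,1_B(y-tv^0),$$

where $J\subset I$ is a closed interval and $B$ is a box within $C\varepsilon$ of $x^0$.

Some coordinate, say $v_1$, varies along $\phi$. Apply Lemma 2 to $B_1\times\{v_1^0\}$, using $J$ and the slightly shrunken components of $I\setminus J$ as the intervals. Under $\pi_t$, a closed polygonal path covers almost every point with signed multiplicity zero. So the segments of colour $J$ cover $y_1$ with signed multiplicity $1_J(t)1_{B_1}(y_1-tv_1^0)$, outside a small set of $(t,y_1)$.

Thus, outside a small set, $g_\phi$ is a finite sum of functions $\pm1_{B'}(y-tv')$. Here $v'$ is in the relative interior of $\phi$, and $B'$ is within $C\varepsilon$ of $x^0$.

For each summand take a tiny $(m-1)$-disc in $\phi$ near $v'$, with the discs disjoint. Redefine $c$ there. On an outer annulus, interpolate linearly to a corner of $B'$. On the inner disc, wrap once around $\partial B'$ with the required orientation.

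The flux at $(t,y)$ is, up to a fixed sign, the winding number about $y$ of the sphere formed by the old and new maps $c+t\,\mathrm{id}$ on the disc. As the disc shrinks, it converges in measure to $\pm1_{B'}(y-tv')$. This proves the claim.

*Conclusion.* Make these changes on all faces, and extend to a field $p_1$ with $\|p_1-p\|\le C\varepsilon$. By (3), outside a set of arbitrarily small measure,

$$d_\sigma[p_1]=d_\sigma[p+w_Q]\quad\text{on }Q,\text{ for all }\sigma\text{ and }Q.$$

Apply Theorem C in every cell, with $r=C\varepsilon$. The sweeps over the faces are null because $p_1$ is Lipschitz there. We obtain a field $q$ with $\|q-p\|\le C_1\varepsilon$ and an exceptional set of measure less than $\eta$, with the following property. If a nonexceptional $z\in Q$ lies on a line $q(e)+e$ with $e\in\sigma$, then $d_\sigma[p+w_Q](z)\ne0$.

Such a point $z$ lies on a line $p(e')+w_Q+e'$ with $e'\in\sigma$. If also $|z-q(e)|\le L-(C_1+2)\varepsilon$, then $|z-p(e')-w_Q|\le L$, contradicting (2). Hence $K(q,L-(C_1+2)\varepsilon)$ lies in the exceptional set. ∎

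## 6. Restoring porosity

To repeat Proposition 6 we need porosity at an arbitrarily fine scale. It is essential to obtain it inside a small set chosen *before* that scale.

A *needle* is a pair $(b,e)\in\mathbb R^n\times M$, with centre $b$ and line $b+e$. For a set $\Lambda$ of needles, $K(\Lambda,L)$ is the union of the corresponding segments of half-length $L$.

**Lemma 7.** For every $\eta>0$ there is a compact set $N$ of needles with $|K(N,2)|<\eta$ and the following property. For every continuous $(H,\gamma):[0,1]^2\to\overline B(0,7)\times M$, there is a continuous $H'$ with $|H'-H|<\eta$ such that $(H',\gamma)$ takes values in $N$.

*Proof.* Treat the charts one at a time. In chart $i$, apply Lemma 4 with $D=[-2,2]^m$, $X=[-30,30]^m$ and a parameter $\eta_i$. Let $N_i$ consist of the needles with centre in $\overline B(0,8)$ on the resulting lines.

Choose a subpolyhedron of the square which is a neighbourhood of $\gamma^{-1}\{|v|_\infty\le1\}$ and lies in $\gamma^{-1}(D)$. Lemma 4 pushes $H$ into $N_i$ there. There are no punctures, since $2<m$. Interpolate with the old map using a cutoff equal to 1 on $\gamma^{-1}\{|v|_\infty\le1\}$.

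Take a compact neighbourhood $N_i^+$ of $N_i$ sweeping measure less than $\eta/n$. Choose the later parameters so small that the later displacements cannot move a needle from $N_i$ out of $N_i^+$. These choices do not depend on $(H,\gamma)$. Put $N=\bigcup N_i^+$. ∎

**Lemma 8.** Let $K\subset Q_0$ be compact and let $\eta>0$. There is a compact set $\mathcal L$ of lines covering measure less than $\eta$ in $Q_0\setminus K$, with the following property. For every $z\in K$ and every path $\gamma$ in $M$, there is a path $\gamma'$ uniformly within $\eta$ of $\gamma$ such that $z+\gamma'(s)\in\mathcal L$ for all $s$.

*Proof.* Work first in chart $i$, and fix small $\delta,\tau>0$. Divide $I$ into closed intervals $J$ of length at most $\tau$. For each $J$, apply Lemma 3 to all the segments $[-30,30]\times\{v\}$ with $v\in\delta\mathbb Z\cap[-2,2]$, inside their $\delta/3$-neighbourhoods. Let $P_J$ be the union of the resulting sets.

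Let $\mathcal L_i$ consist of the lines $(x,v)$ with $|v|_\infty\le2$ such that, for some $J$, the line meets $K$ at a time in $J$ and $(x_j,v_j)\in P_J$ for some $j$.

A point of such a line with $\operatorname{dist}(t,J)<\tau$ is within $C\tau$ of $K$. Every other point has $y_j\in\pi_tP_J$ with $\operatorname{dist}(t,J)\ge\tau$. Choose first $\tau$ and then the errors in Lemma 3. The measure covered in $Q_0\setminus K$ is then arbitrarily small.

By the covering assertion of Lemma 3, the directions of the lines of $\mathcal L_i$ through any $z\in K$ contain a grid of hyperplanes $v_j=\text{const}$ in $[-2,2]^m$. Its mesh is at most $2\delta$ in every coordinate. A path in $|v|_\infty\le3/2$ can be pushed onto this grid by general position and radial projection, with displacement $O(\delta)$.

Now combine the charts exactly as in Lemma 7, using cutoffs, small compact neighbourhoods of the $\mathcal L_i$, and successively smaller values of $\delta$. ∎

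**Proposition 9.** Let $q$ be a smooth field with $|K(q,L)|<\eta$. Suppose that for every $z\in\mathbb R^n$ there is a field $q_z$ with $\|q_z-q\|<\rho$ and $z\notin K(q_z,L)$.

Then there is a compact set $K^*$ with $|K^*|<\eta$ such that, for every $\delta>0$, some field $q'$ satisfies

$$\|q'-q\|\le C\rho,\qquad K(q',L)\subset K^*,\qquad(q',L)\text{ is }\delta\text{-porous}.$$

*Proof.* **Step 1: the set $K^*$.** Make the following choices in order.

- Let $\Lambda_1$ be a small compact neighbourhood of the graph of $q$.
- Apply Lemma 8 to $K(q,L)$, with a parameter small in terms of $\Lambda_1$, $\rho$ and the Lipschitz constant of $q$. Let $\Lambda_2$ be the set of needles with centre in $\overline B(0,7)$ on the resulting lines.
- Take small bounded open neighbourhoods $W_0\supset\Lambda_1\cup\Lambda_2$ and $W_1\supset\overline{W_0}$.
- Apply Lemma 7 with a parameter smaller than $\rho$ and than the distance from $W_0$ to the complement of $W_1$. Let $W$ be the union of $W_1$ and a small open neighbourhood of $N$.

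Each choice adds arbitrarily little swept measure. Thus we can arrange that $K^*=K(\overline W,L)$ has measure less than $\eta$.

**Step 2: arcs.** Now let $\delta$ be given. On the $n$-manifold $E=\{(e,u):u\in e\}$, consider the proper smooth map $F(e,u)=q(e)+u$. Put $E_L=\{|u|\le L\}$.

Choose a finite $\delta/2$-dense set $Y\subset Q_0$ of regular values of $F$ outside $F(\partial E_L)$. Choosing its points one at a time, we can ensure that no line $q(e)+e$ contains two of them. Only finitely many of these lines meet $Y$; call their directions *special*. For porosity it suffices to make $K(q',L)$ miss $Y$.

Fix $z\in Y\cap K(q,L)$. Take the linear homotopy from $F|_{E_L}$ to the corresponding map for $q_z$. Perturb it to be smooth and transverse to $z$, also on the boundary, keeping the initial map fixed and the final map away from $z$. The preimage of $z$ is a compact 1-manifold.

Project to $E_L$ those arcs of this 1-manifold which start at the initial map. We obtain paths $(\gamma(s),u(s))$ with $|F(\gamma,u)-z|<2\rho$ that account for each point of $F^{-1}(z)\cap E_L$ exactly once. They are of two types.

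- A *paired* path joins two such points. Their local degrees are opposite with respect to an orientation transported along the path.
- An *exit* path joins one such point to $\partial E_L$. Prolong it radially so that $|u(1)|=L+\rho$.

Call $s=0$ a *fixed end*, and also $s=1$ for a paired path.

Replace $\gamma$ by the nearby path given by Lemma 8, adding short connecting arcs to retain the fixed ends. Project $u(s)$ onto the new direction, and put $b(s)=z-u(s)$. The needles $(b(s),\gamma(s))$ lie in $\Lambda_1$ along the connecting arcs, and in $\Lambda_2$ elsewhere. Their lines pass through $z$, and $|b(s)-q(\gamma(s))|<4\rho$. At fixed ends $b=q\circ\gamma$. For an exit path, $|b(1)-z|>L$.

Do this for every $z$. Since $m\ge3$, a further small perturbation, with the needles staying in $W_0$ and their lines still passing through $z$, achieves the following:

- all the paths $\gamma$ are pairwise disjoint smooth embedded arcs;
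- they avoid the directions determined by pairs of points of $Y$;
- they meet special directions only at fixed ends.

These small changes do not affect the transported orientations.

**Step 3: strips.** For each arc put

$$H(s,\lambda)=(1-\lambda)q(\gamma(s))+\lambda b(s).$$

Let $\Delta_1\subset[0,1]^2$ be the union of the side $\lambda=1$ and the sides over fixed ends. On $\Delta_1$ we have $H(s,\lambda)=b(s)$. Put $\Delta_0=\Delta_1\cup\{\lambda=0\}$. On $\Delta_0$, the needles $(H(s,\lambda),\gamma(s))$ lie in $W_0$.

Apply Lemma 7, and interpolate using a cutoff which is 0 on $\Delta_0$ and 1 wherever the needle is outside $W_0$. This changes $H$ by less than $\rho$ and puts all its needles in $W$.

For a fixed direction, the centres whose line meets $Y$ form a set of codimension $m>2$. After another small perturbation of $H$ off $\Delta_0$, we therefore have:

$$\text{the line }H(s,\lambda)+\gamma(s)\text{ meets }Y\text{ only if }(s,\lambda)\in\Delta_1,\text{ and then only at }z.\tag{4}$$

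**Step 4: cancellation.** Let $T$ be the closed $\theta$-neighbourhood of an arc $\gamma$. For small $\theta$ these sets are disjoint topological balls, and contain no special directions except the fixed ends. For $e\in T$, let $\gamma(s(e))$ be the nearest point of the arc, and put $\lambda(e)=1-\operatorname{dist}(e,\gamma)/\theta$. Define

$$q_1(e)=q(e)+H(s(e),\lambda(e))-H(s(e),0)$$

on $T$, and $q_1=q$ outside these sets. This is a field. As $\theta\to0$, its needles over $T$ are uniformly close to the corresponding needles of $H$, so they lie in $W$.

Let $\Delta'$ be the open $\kappa$-neighbourhood of $\Delta_1$ in the square, and put

$$\Omega=\{e\in\operatorname{int}T:(s(e),\lambda(e))\in\Delta'\}.$$

This open set is connected. It contains the arc, and each of its points is joined to the arc by a shortest geodesic inside $\Omega$.

Choose first $\kappa$ and then $\theta$ small. By (4) and compactness, the lines of $q_1$ over $T\setminus\Omega$ miss $Y$; on $\partial T$ this holds because $q_1=q$. Over $\overline\Omega$, the needles of $q_1$ are as close as we wish to the needles $(b(s),\gamma(s))$.

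Trivialize the bundle $e^\perp$ isometrically over $T$. Let $\xi(e)\in\mathbb R^m$ be the component of $q_1(e)-z$ orthogonal to $e$. It is arbitrarily small on $\overline\Omega$ and nonzero on $T\setminus\Omega$.

We use Hopf's extension theorem: if a map on the closure of a bounded connected open subset of $\mathbb R^m$ has no boundary zeros and has degree zero, then its boundary values have a zero-free extension. By radial truncation, the extension need not increase the supremum norm.

For a paired arc, the degree of $\xi$ on $\Omega$ equals its degree on $T$, which can be computed from $q$. It is the sum of two opposite indices, and so is zero. Replace $\xi$ in $\Omega$ by an equally small zero-free map $\xi'$ with the same boundary values.

For an exit arc, prescribe on a small ball around $\gamma(1)$ a small map of degree $\deg(\xi,\Omega,0)$ vanishing only at $\gamma(1)$. Apply Hopf's theorem to the rest of $\Omega$. This gives a small $\xi'$ whose only zero is $\gamma(1)$.

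Put $q'=q_1+\xi'-\xi$ on each $\Omega$, and $q'=q_1$ elsewhere. Since this correction is small, the graph stays in $W$, and the lines over $\Omega$ still miss $Y\setminus\{z\}$. Such a line contains $z$ only at the end $\gamma(1)$ of an exit arc. There the centre is $b(1)$, and $|b(1)-z|>L$, so the segment misses $z$.

Outside the sets $T$, no segment of $q$ contains a point of $Y$, by Step 2. Hence $K(q',L)\subset K^*\setminus Y$, and $\|q'-q\|\le C\rho$. ∎

## 7. Proof of Theorem A

Suppose that $(p,L)$ is $\varepsilon$-porous, and let $q$ be given by Proposition 6. Every point is omitted by $K(p+w,L)$ for some $|w|<\varepsilon$. So Proposition 9 applies to $q$, with half-length $L-C\varepsilon$ and $\rho=(C+1)\varepsilon$. We obtain a constant $C_0=C_0(n)$ with the following property.

> **(∗)** If $(p,L)$ is $\varepsilon$-porous and $\eta>0$, there is a compact set $K^*$ with $|K^*|<\eta$ such that, for every $\delta>0$, some field $p'$ satisfies $\|p'-p\|\le C_0\varepsilon$ and $K(p',L-C_0\varepsilon)\subset K^*$, and $(p',L-C_0\varepsilon)$ is $\delta$-porous.

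Fix a small $\varepsilon_0$ with $2C_0\varepsilon_0<1$. Choose a finite $\varepsilon_0/2$-dense set $Y\subset Q_0\setminus\{0\}$, no two points of which lie on one line through the origin. Using bump functions, choose a field with $p_0(e)\in e$, $\|p_0\|\le5$, and

$$p_0(\mathbb Rz)=-5z/|z|\qquad(z\in Y).$$

Only the segment with direction $\mathbb Rz$ could contain $z$, and it does not. Thus $(p_0,L_0)$ is $\varepsilon_0$-porous, where $L_0=2$.

Given an $\varepsilon_k$-porous pair $(p_k,L_k)$, apply (∗) with $\eta=2^{-k}$ to obtain $K_k^*$. Then choose $\varepsilon_{k+1}\le\varepsilon_k/2$ so small that the closed $2C_0\varepsilon_{k+1}$-neighbourhood of $K_k^*$ still has measure less than $2^{-k}$. Let $p_{k+1}$ be the field given by (∗) for $\delta=\varepsilon_{k+1}$, and put $L_{k+1}=L_k-C_0\varepsilon_k$.

Throughout, $\|p_k\|\le6$ and $L_k\ge1$. The fields converge uniformly to a field $p$, with $\|p-p_{k+1}\|\le2C_0\varepsilon_{k+1}$. Hence $K(p,1)$ lies in the chosen neighbourhood of $K_k^*$ for every $k$. Therefore $|K(p,1)|=0$. ∎

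## References

[BCL] H. Brezis, J.-M. Coron, E. Lieb, *Harmonic maps with defects*, Comm. Math. Phys. 107 (1986).

[BJJ] T. Banakh, E. Jabłońska, W. Jabłoński, *The continuity of additive and convex functions which are upper bounded on non-flat continua in $\mathbb R^n$*, Topol. Methods Nonlinear Anal. 54 (2019).

[CC] A. Chang, M. Csörnyei, *The Kakeya needle problem and the existence of Besicovitch and Nikodym sets for rectifiable sets*, Proc. London Math. Soc. 118 (2019), 1084–1114.

[Cu] F. Cunningham, *The Kakeya problem for simply connected and for star-shaped sets*, Amer. Math. Monthly 78 (1971).

[Da] R. O. Davies, *On accessibility of plane sets and differentiation of functions of two real variables*, Proc. Cambridge Philos. Soc. 48 (1952).

[DLR] T. Dobrowolski, M. Levin, L. Rubin, *Certain 2-stable embeddings*, Topology Appl. 80 (1997).

[FG] Y. Fu, S. Gan, *On Kakeya maps with regularity assumptions*, arXiv:2009.09108.

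[HL] K. Héra, M. Laczkovich, *The Kakeya problem for circular arcs*, Acta Math. Hungar. 150 (2016), 479–511; arXiv:1802.00290.

[JJKM] E. Järvenpää, M. Järvenpää, T. Keleti, A. Máthé, *Continuously parametrized Besicovitch sets in $\mathbb R^n$*, Ann. Acad. Sci. Fenn. Math. 36 (2011), 411–421.

[Ku] K. Kuratowski, *Topology*, Vol. II, Academic Press, 1968.

[Na] S. B. Nadler, *Continuum Theory: An Introduction*, Marcel Dekker, 1992.

[ON] T. C. O'Neil, *A note on the parameterisation of Besicovitch sets*, arXiv:0901.3456.
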